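\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{dfns}[thm]{Definitions}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
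\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Classification of $C^*$-algebras of labelled graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the labelled graph $C^*$-algebras of real rank zero by a countable homotopy invariant, with no restriction on their ideals. We show that this class contains the crossed product of every aperiodic homeomorphism of the Cantor set. We also classify the gauge actions on all labelled graph $C^*$-algebras by their dimension triples.
\end{abstract}

\maketitle

\section{Introduction}

This paper addresses two questions: when are the $C^*$-algebras of two labelled graphs isomorphic, and when are their gauge actions conjugate?

Bates and Pask introduced these algebras in \cite{bp1} as a common setting for graph algebras, ultragraph algebras and the algebras of shift spaces. In \cite{bp2} they gave conditions for simplicity and pure infiniteness, and used the Dyck shifts to show that a unital labelled graph algebra need not be a graph algebra. The class is in fact far larger. It contains simple algebras which are neither AF nor purely infinite \cite{jkkp}, and it consists of the algebras of all partially defined local homeomorphisms of totally disconnected spaces (see \cite{bcm,dck}). In particular it contains $C(X)\rtimes\Z$ for every homeomorphism of the Cantor set $X$.

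Our first main result, Theorem \ref{main}, classifies the labelled graph algebras of real rank zero. Two of them are stably isomorphic if and only if they are stably homotopy equivalent, and if and only if their \emph{transport categories} are equivalent. This invariant is written down directly from the dynamics. It assembles the Murray--von Neumann semigroup and the $K_1$-classes of unitaries in corners into one object. In Theorem \ref{rr0} we show that real rank zero is equivalent to Condition (K), whose necessity goes back to Carlsen and Kang \cite{ck}.

The closest earlier results concern separate parts of this class. Crossed products of minimal Cantor systems are classified in \cite{gps} by means of Elliott's theorem \cite{ell}, and certain non-minimal systems are treated in \cite{bns,her}. Unital graph algebras, of any real rank, are classified in \cite{errs}. Algebras which absorb $\mathcal{O}_\infty$ are classified by ideal-related $KK$-theory, by a theorem of Kirchberg (see \cite{gabe}). The algebras in Theorem \ref{main} may have uncountably many ideals, and may have elementary, stably finite and purely infinite subquotients all at once. The idea of recording more than the $K$-groups of ideals appears in the obstruction class of Bentmann and Meyer \cite{bm}.

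Our second main result, Theorem \ref{gauge}, needs no hypothesis on real rank. It says that the gauge action on a labelled graph algebra is determined by the scaled dimension triple of its skew product. For primitive finite graphs this is due to Bratteli and Kishimoto \cite{bk}, and for amplified graphs to Eilers, Ruiz and Sims \cite{ers}. Bilich, Dor-On and Ruiz \cite{bdr} obtained a stable equivariant homotopy equivalence for essential finite graphs. For directed graphs the statement is the $C^*$-algebraic form of a conjecture of Hazrat (see \cite{ch}), whose ring-theoretic form is false \cite{bd}. Our concern is with general labelled spaces. Their algebras need not be semiprojective, they may have uncountably many periodic points of each period, and the uniqueness statement on which one would like to base a proof is false for them (Example \ref{needed}). We do not settle the classification without gauge actions when Condition (K) fails.

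Several of our tools are borrowed. We use variants of Krieger's marker lemma (see \cite[\S10.1]{lm}) and Berg's technique \cite{berg}. Comparing two families of partial isometries by solving a coboundary equation is R{\o}rdam's method \cite{ror}, and the absorption of short cycles into long ones is in the spirit of Kishimoto \cite{kis}. The last intertwining argument follows Evans and Kishimoto \cite{ek}, although our automorphisms need not have the Rokhlin property.

Section \ref{defs} fixes notation and section \ref{tools} prepares the tools. In section \ref{perturb} we prove Proposition \ref{key}, on which both main theorems depend: a small perturbation of the shift is approximately inner unless it has too many short cycles. In section \ref{condK} we prove Theorem \ref{rr0} and identify the transport category, and in section \ref{class} we prove Theorem \ref{main}. Gauge actions are classified in section \ref{gaugesec}. Finally, in section \ref{examples}, we apply the results to homeomorphisms and to presentations of shift spaces.

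\section{Definitions and notation}\label{defs}

\subsection*{Labelled spaces}
A labelled space $(E,\cL,\cB)$ consists of a directed graph $E$, a labelling $\cL$ of its edges, and an accommodating family $\cB$ of sets of vertices. We write $r(F,a)$ for the set of ranges of the edges labelled $a$ with source in $F$. The algebra $C^*(E,\cL,\cB)$, generated by projections $p_F$ and partial isometries $s_a$, is defined as in \cite{bcp}.

\subsection*{Standing assumption}
The alphabet and $\cB$ are countable, the labelled space is weakly left-resolving, and $\cB$ is closed under relative complements. For a left-resolving graph as in \cite{bp2}, the last condition amounts to including the generalised vertices in $\cB$.

\subsection*{Systems}
A \emph{system} $(X,\sigma)$ is a second countable, locally compact, totally disconnected Hausdorff space $X$ with a local homeomorphism $\sigma$ from an open set $\dom\sigma\subseteq X$ into $X$. Its Deaconu--Renault groupoid is
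\[
G=\{(x,i-j,y):\sigma^ix=\sigma^jy\}.
\]
We put $B=C^*(X,\sigma)=C^*(G)$. The middle coordinate defines the gauge action $\gamma$. A \emph{bisection} will always be compact and open, and is identified with its characteristic function. The elements of degree zero form an AF equivalence relation $G_0$, called \emph{tail equivalence}. Note that tail equivalent periodic points are equal.

A \emph{section} is a compact open set $V\subseteq\dom\sigma$ on which $\sigma$ is injective, and $s_V$ is the bisection $\{(x,1,\sigma x):x\in V\}$. The algebra $B$ is universal for $C_0(X)$ and elements $s_V$ such that
\begin{equation}\label{rel}
s_Vs_V^*=1_V,\qquad s_V^*s_V=1_{\sigma V},\qquad s_{V\sqcup V'}=s_V+s_{V'} .
\end{equation}
Every labelled graph algebra is equivariantly isomorphic to some $C^*(X,\sigma)$ \cite{bcm,dck}. Conversely, given a system, divide $\dom\sigma$ into sections $V_a$, draw an edge labelled $a$ from each $x\in V_a$ to $\sigma x$, and let $\cB$ be the compact open sets. The relations of this labelled space are \eqref{rel}. We therefore work with systems.

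\subsection*{The skew product}
On $Z=X\times\Z$ put $\Sigma(x,i)=(\sigma x,i+1)$, and let
\[
R=\{((x,i),(y,j)):(x,j-i,y)\in G\}.
\]
Two points are equivalent when their $\Sigma$-orbits meet. This is an AF relation, and it restricts to $G_0$ on each \emph{level} $X\times\{i\}$. The AF algebra $A=C^*(R)$ is the fixed point algebra of $B\otimes\K(\ell^2\Z)$, where $e_{ij}$ has degree $i-j$. We write $A_c$ for the span of the bisections of $R$. The \emph{standard translation} $(x,i)\mapsto(x,i-1)$ induces an automorphism $\alpha$ of $A$. The \emph{dimension triple} of the system is $(K_0(A),K_0(A)^+,\alpha_*)$. Its \emph{scale} is the set of classes of projections in $B^\gamma\otimes e_{00}$. If $\dom\sigma=X$, then
\[
K_0(A)=\varinjlim(C_c(X,\Z),\sigma_*),\qquad\text{where }(\sigma_*g)(y)=\sum_{\sigma x=y}g(x).
\]

To \emph{stabilise} a system we pass to $X\times\{0,1,\dots\}$ with the map $(x,0)\mapsto(\sigma x,0)$ and $(x,n)\mapsto(x,0)$ for $n\ge1$. This replaces $B$ by $B\otimes\K$ and $(A,\alpha)$ by $(A\otimes\K,\alpha\otimes\id)$.

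An \emph{$R$-map} is a map $S$ from a compact open subset of $Z$ into $Z$ such that $y\mapsto(Sy,y)$ is a continuous map into $R$. The group $[[R]]$ consists of the homeomorphisms which are $R$-maps on a compact open set and the identity elsewhere. We regard its elements as unitaries in $1+A_c$, and use the same notation for other relations. We give $\Aut(R)$ the topology of pointwise convergence on the discrete set of bisections. Thus $\psi S\psi^{-1}$ is a locally constant function of $\psi$, for each $R$-map $S$. An automorphism of $R$ is a \emph{translation} if it has the form $w\varphi$, where $w\in[[R]]$ and $\varphi$ is the standard translation for some identification of $R$ with the skew product of a system.

We use two standard facts about AF relations (see \cite{kr} and \cite[\S III.1]{ren}).
\begin{itemize}
\item[(AF1)] An isomorphism of their scaled ordered $K_0$-groups is induced by an isomorphism of the relations.
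\item[(AF2)] If $\psi,\chi\in\Aut(R)$ agree on $K_0$, then $\psi$ lies in the closure of $[[R]]\chi$, and $\psi,\chi$ act in the same way on closed $R$-invariant sets.
\end{itemize}

\subsection*{Frames and windows}
For a partially defined map $\tau$, let $\Per_N(\tau)$ be the set of points of period at most $N$. A set $M$ is \emph{$N$-separated} if $M\cap\tau^{-j}M=\emptyset$ for $0<j<N$.

A \emph{frame} is a pair of compact open sets $X_0$ and $D\subseteq\dom\sigma$ with $D\cup\sigma D\subseteq X_0$, together with a partition of $D$ into sections $D_1,\dots,D_d$. We write $\sigma_D=\sigma|_D$ and $s_a=s_{D_a}$. The \emph{$N$-completion} of a map $D\to X_0$ is its extension to $X_0\sqcup\Z/(N+1)$ which sends $X_0\setminus D$ to $0$ and adds one on $\Z/(N+1)$. It has no new points of period at most $N$.

\begin{rmk}\label{trap}
The map $\sigma$ is injective on the compact set $\Per_N(\sigma_D)$, so this set lies in a section $W\subseteq D$. By compactness, every sufficiently fine clopen partition of $X_0$ has the property that $\Per_N(g\sigma_D)\subseteq W$ for each map $g$ which preserves its atoms.
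\end{rmk}

Let $\theta$ be a partial injection of a set whose points are coloured. The \emph{itinerary} of $y$ is the sequence of colours of $\theta^jy$, $j\in\Z$, with a blank wherever $\theta^jy$ is undefined. Its restriction to $[-n,n]$ is the \emph{$n$-window} of $y$.

\begin{rmk}\label{windows}
If a permutation $u$ preserves $n$-windows, then each point has the same $n$-window for $u\theta$ as for $\theta$. This follows by comparing the $j$th entries by induction on $|j|$.
\end{rmk}

\subsection*{Results of Lin}
Let $U_0$ denote the identity component of the unitary group.
\begin{itemize}
\item[(L1)] In a unital $C^*$-algebra of real rank zero, every element of $U_0$ is a limit of unitaries with finite spectrum \cite{lin1}.
\item[(L2)] In such an algebra, a unitary with trivial $K_1$-class lies in $U_0$ \cite{lin2}.
\item[(L3)] For each $\delta>0$ there is $\eps>0$ such that two self-adjoint contractions in a finite-dimensional $C^*$-algebra, with commutator of norm less than $\eps$, are within $\delta$ of commuting self-adjoint elements \cite{lin3}.
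\end{itemize}

\section{Markers and Berg's technique}\label{tools}

\begin{lem}\label{marker}
Let $\tau$ be a continuous self-map of a compact, totally disconnected metric space, and let $K$ be a clopen set disjoint from $\Per_N(\tau)$.
\begin{itemize}
\item[(i)] There are $L$ and an $N$-separated clopen set $M$ such that, if $\tau^Lx\in K$, then $\tau^jx\in M$ for some $0\le j\le L$.
\item[(ii)] There is an $N$-separated clopen set $M$ such that, if $x\in K$, then $\tau^jx\in M$ for some $0\le j<2N$.
\end{itemize}
\end{lem}

\begin{proof}
Partition $K$ into $(N+1)$-separated clopen sets $V_1,\dots,V_r$. Put $f=i$ on $V_i$ and $f=0$ off $K$. Call $n\ge N$ a peak of $x$ if $f(\tau^nx)>f(\tau^jx)$ whenever $0<|j-n|\le N$. Let $L=2rN$, and let $M_1$ be the set of $x$ with a peak at $(r+1)N$. It is clopen and $N$-separated. If $\tau^Lx\in K$, we reach a peak from $L$ by at most $r-1$ steps of length at most $N$, each of which increases $f$. So $M_1$ satisfies (i).

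For (ii) put
\begin{align*}
M_2&=\{x\in K:\tau^jx\notin K\text{ for }1\le j\le L+N\},\\
M_3&=\{x\in M_1:\tau^jx\in K\text{ for some }0\le j\le L,\ \tau^jx\notin M_2\text{ for }0\le j<N\}.
\end{align*}
The definitions show that $M_4=M_2\cup M_3$ is $N$-separated. If the forward orbit of $x\in K$ misses $M_2$, it visits $K$ infinitely often, and so meets $M_3$ by (i). Hence the first time $h(x)\ge0$ at which the orbit meets $M_4$ is finite on $K$, and by compactness it is at most some $L'$ there. Let
\[
M_5=\{x:h(x)\le L',\ N\mid h(x)\},\qquad M=\{x\in M_5:\tau^jx\notin M_5\text{ for }0<j<N\}.
\]
Then $M$ is $N$-separated and contains $M_5\setminus M_4$. A point of $K$ reaches $M_5$ in fewer than $N$ steps. If the point reached is not in $M$, it lies in $M_4$ and is followed in fewer than $N$ steps by another point of $M_5$. That point is not in $M_4$, so it is in $M$.
\end{proof}

For the next lemma, let $1\in\fD\subseteq\fA$ be $C^*$-subalgebras of a unital $C^*$-algebra, with $\fD$ commutative and $\fA$ of real rank zero. Let $s_1,\dots,s_d$ be partial isometries with orthogonal ranges such that $s_a\fA s_a^*\subseteq\fA$ and $s_a\fD s_a^*\cup s_a^*\fD s_a\subseteq\fD$. For a finite set $\cP$ of projections in $\fD$ put
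\[
\cP^0=\cP\cup\{s_a^*s_a,s_as_a^*:1\le a\le d\},\qquad \cP^{n+1}=\cP^n\cup\bigcup_as_a^*\cP^ns_a .
\]
The commutant $\fA_n$ of $\cP^n$ in $\fA$ is a finite direct sum of corners of $\fA$. The map $\lambda(c)=\sum_as_acs_a^*$ is a homomorphism on $\fA_0$, where it satisfies $\lambda(c)s_a=s_ac$, and it carries $\fA_{n+1}$ into $\fA_n$. For a unitary $v$ put $\tilde\lambda(v)=1+\lambda(v-1)$.

\begin{lem}\label{sweep}
Let $e,f\in\fD$ be projections with $e\lambda^j(e)=0$ for $0<j<N$. Let $z\in U_0(\fA_{L+N})$ satisfy $(z-1)(1-f)=0$. Suppose that either
\begin{itemize}
\item[(a)] $\fA$ is AF, $L=0$ and $f=e$; or
\item[(b)] $e\in\cP$ and $\lambda^L(f)\prod_{j=0}^L\lambda^j(1-e)=0$.
\end{itemize}
Then there is $v\in U_0(\fA_0)$ with $\|vs_av^*-zs_a\|<4/N$ for all $a$. If $\fA$ is AF and we only have $\|(z-1)(1-f)\|\le\delta<1/4$, the same holds with bound $4/N+4\delta$.
\end{lem}

\begin{proof}
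Put $\kappa(c)=\lambda((1-e)c)$ and $z_j=1+\kappa^j(z-1)$. In both cases $z_{L+1}=1$, and $w=z_0z_1\cdots z_L\in\fA_N$ commutes with $e$, with $ew\in U_0(e\fA_Ne)$. Since $w=z(1+\kappa(w-1))$, we have
\[
w^*z\tilde\lambda(w)=1+\lambda(e(w-1)).
\]
By (L1) this is arbitrarily close to $\exp(i\lambda(h))$ for some $h=h^*\in e\fA_Ne$ with $\|h\|\le\pi$. Put $H=\sum_{j=1}^{N-1}(1-j/N)\lambda^j(h)$ and $v=w\exp(iH)$. The elements $\lambda(h),\dots,\lambda^N(h)$ are mutually orthogonal, and
\[
\lambda(h)+\lambda(H)-H=\frac1N\sum_{j=1}^N\lambda^j(h).
\]
So we can arrange that $\|v^*z\tilde\lambda(v)-1\|<4/N$. The conclusion follows because $\tilde\lambda(v)s_a=s_av$. For the last statement, replace $z$ by the unitary part of $fzf+1-f$, which is within $4\delta$ of $z$.
\end{proof}

We shall need markers which are invariant under a prescribed compact part of $R$. They will be pulled back along the following map.

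\begin{lem}\label{base}
Let $W\subseteq Y\subseteq Z$ be compact and open, and let $\theta=\varphi S:W\to Y$, where $\varphi$ is a translation and $S$ is an $R$-map. Let $K\subseteq R$ be compact and $N\ge1$. There are a continuous self-map $\tau$ of a compact, totally disconnected metric space $\Omega$, a continuous map $b:Y\to\Omega$, and a clopen set $\Omega_0\supseteq\Per_N(\tau)$ such that:
\begin{itemize}
\item[(i)] $b\theta=\tau b$ on $W$, and $b(y)=b(z)$ for $(y,z)\in K\cap(Y\times Y)$;
\item[(ii)] $\tau$ is injective on $\Omega_0$, and locally over $\Omega_0$ the map $b$ is a trivial covering with finitely many sheets, which it identifies with one another by $R$-maps;
\item[(iii)] equivalent points of $b^{-1}(\Per_N(\tau))$ have the same image under $b$.
\end{itemize}
\end{lem}

\begin{proof}
After changing $S$ we may assume that $\varphi$ is standard. Choose a frame and $k$ so that $Y\cup SW\subseteq X_0\times[-k,k]$, and so that each pair in $K$ or in the graph of $S$ merges by level $k$ under $\Sigma|_{D\times\Z}$. Let $\tau$ be the $N$-completion of $\sigma_D$, and put $b(x,i)=\tau^{k-i}x$. Then (i) holds. Over $X_0$, the map $y\mapsto(b(y),k)$ is an $R$-map, and hence a local homeomorphism on a compact set. So (ii) holds with $\Omega_0$ the section in Remark \ref{trap}. Part (iii) holds because tail equivalent periodic points are equal.
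\end{proof}

\begin{rmk}\label{patch}
The map $\tau$ has finite order on the compact set $\Per_N(\tau)$. Suppose a neighbourhood of each orbit $O\subseteq\Per_N(\tau)$ is given. Then there are finitely many orbits $O_i$ and disjoint clopen sets $\Omega_i$, each inside the neighbourhood of $O_i$, which cover $\Per_N(\tau)$ and meet it in $\tau$-invariant sets.
\end{rmk}

\section{Perturbations of the shift}\label{perturb}

We begin with finite sets. A partial injection $\theta$ is identified with the partial isometry $\delta_y\mapsto\delta_{\theta y}$.

\begin{lem}\label{eigen}
If two permutations of a set of $\nu$ points each have at most $\kappa$ cycles, then one is within $2\pi(\kappa-1)/\nu$ of a unitary conjugate of the other.
\end{lem}

\begin{proof}
List the eigenvalues of either as $e^{2\pi it_j}$, with $0\le t_1\le\dots\le t_\nu<1$. A cycle of length $l$ contributes $\lfloor lt\rfloor+1$ of the $t_j$ in $[0,t]$. So their total number lies in $(\nu t,\nu t+\kappa]$, and hence $(j-\kappa)/\nu\le t_j\le(j-1)/\nu$. Now match the eigenvectors in order.
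\end{proof}

\begin{lem}\label{finite}
Given $c\ge1$ and $\eps>0$, there are $Q,L,n\ge1$ with the following property. Let $\theta$ be a partial injection of a finite set $C$ with at most $c$ colours, and let $u$ be a permutation of $C$ which preserves $n$-windows. Suppose that
\begin{itemize}
\item[(i)] distinct periodic points of $\theta$ have distinct colours;
\item[(ii)] if $y$ and $\theta^{jQ}y$, with $1\le j\le L$, have the same colour and are both fixed by $(u\theta)^Q$, then they are equal.
\end{itemize}
Then there is a unitary $w$ on $\ell^2(C)$, commuting with the colours, such that $\|w\theta w^*-u\theta\|<\eps$.
\end{lem}

\begin{proof}
Fix $N\ge2$ with $38/N<\eps$. Put $P=N!$, $Q=P^2$, $L=NP$, $m=NQ$ and $k=(m+3)P$. Several sets below are determined by windows whose radii depend only on $N$ and $c$, and we take $n$ larger than all these radii. Write $\theta_1\approx_\delta\theta_2$ if a unitary commuting with the colours conjugates $\theta_1$ to within $\delta$ of $\theta_2$.

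From each shift orbit of $P$-periodic sequences of colours choose one sequence $\xi$, and let $q=q(\xi)$ be its least period. Put
\[
Y_\xi=\{\theta^{jq}y:|j|\le m,\text{ and the itinerary of $y$ agrees with $\xi$ on }[-k,k]\}.
\]
For $0\le i\le q$, the points of $\theta^iY_\xi$ have the $2P$-window of the $i$th shift of $\xi$. So the sets $\theta^iY_\xi$ with $0\le i<q$ are mutually disjoint. Let $Y$ be their union. Each of them is determined by windows, and so is invariant under $u$. Write $u=u_1u_2$, with $u_2$ supported on $Y$ and $u_1$ supported off $Y$. By Remark \ref{windows}, $\theta$ and $u_2\theta$ have the same $n$-windows.

By (i), $Y_\xi$ has at most one periodic point. The rest of it divides into maximal \emph{strings} $y,\theta^qy,\dots,\theta^{(l-1)q}y$, with $l\ge NQ$. Call $y$ the entrance and $\theta^{lq}y$ the exit of this string. Let $\rho$ interchange the entrance and exit of every string. Then $\rho$ preserves $2P$-windows.

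A maximal stretch of a $\theta$-orbit on which the colours are $P$-periodic carries at most one string, whose entrance and exit are at least $2P$ from the ends of the stretch. Two such stretches overlap in fewer than $P$ points. So the support of $\rho$ is $N$-separated for $\theta$. It is determined by windows, so it is also $N$-separated for $u_2\theta$, and it is the support of $u_2\rho u_2^{-1}$. Lemma \ref{sweep}(a) gives
\[
\theta\approx_{4/N}\rho\theta\qquad\text{and}\qquad u_2\theta\approx_{4/N}(u_2\rho u_2^{-1})u_2\theta=u_2\rho\theta .
\]

The maps $\rho\theta$ and $u_2\rho\theta$ agree off $Y$, and both permute the sets $\theta^iY_\xi$, $0\le i<q$, cyclically. Let $\nu=|Y_\xi|>0$. We claim that their $q$th powers have at most $1+4\nu/N$ cycles on $Y_\xi$. For $\rho\theta$ there is one cycle for each string and at most one other. For $u_2\rho\theta$, at most $\nu/N$ cycles contain an entrance, and at most $\nu/N$ have length greater than $N$. The others are cycles of $(u\theta)^q$ of length at most $N$, so their points are fixed by $(u\theta)^Q$. By (ii), any $NQ$ consecutive points of a string include at most $Q$ such fixed points, one in each class of positions modulo $Q$. So $Y_\xi$ contains at most $1+2\nu/N$ of them, which proves the claim.

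Lemma \ref{eigen} now gives a unitary $w_\xi$ on $\ell^2(Y_\xi)$ which conjugates the first $q$th power to within $8\pi/N$ of the second. Using $(u_2\rho\theta)^iw_\xi(\rho\theta)^{-i}$ on $\ell^2(\theta^iY_\xi)$, and $1$ off $Y$, we obtain $\rho\theta\approx_{8\pi/N}u_2\rho\theta$.

Finally, apply Lemma \ref{marker}(ii) to the shift on all sequences of colours and blanks, with $K$ the set of sequences which are not $P$-periodic on $[-k-P,k+P]$. The itinerary of every point outside $Y$ lies in $K$. Let $e$ be the set of points whose $u_2\theta$-itinerary lies in the marker set. Lemma \ref{sweep}(b) applies to $u_2\theta$, with $z=u_1$, $f=1_{C\setminus Y}$ and $2N$ in place of $L$. It gives $u_2\theta\approx_{4/N}u\theta$. The total error is $(12+8\pi)/N<\eps$.
\end{proof}

Given a frame and $u\in[[G_0|_{X_0}]]$, the partial isometries $s_au^*$ are related to the map $u\sigma_D$ as the $s_a$ are related to $\sigma_D$.

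\begin{prop}\label{key}
Fix a frame, a finite family $\cP$ of clopen subsets of $X_0$, and $\eps>0$. There are $Q,L\ge1$ and a clopen partition $\cQ$ of $X_0$ with the following property. Suppose that $u\in[[G_0|_{X_0}]]$ preserves the atoms of $\cQ$, and that
\begin{itemize}
\item[(T)] if $x$ and $\sigma_D^{jQ}x$, with $1\le j\le L$, are tail equivalent and are both fixed by $(u\sigma_D)^Q$, then they are equal.
\end{itemize}
Then there is a unitary $v$ in the span of the bisections of $G_0|_{X_0}$ which commutes with $\cP$ and satisfies $\|vs_av^*-s_au^*\|<\eps$ for all $a$.
\end{prop}

\begin{proof}
Let $\fA=C^*(G_0|_{X_0})$, represented faithfully on $\ell^2(X_0)$, and let $\fD=C(X_0)$. By density it suffices to find $v$ in $\fA$.

\emph{Step 1.} Let $W\subseteq D$ be a section, $\theta=\sigma|_W$ and $t=s_W^*$. Let $\cP_1$ be a finite family of clopen sets and $0<\delta<1$. We find $Q,L,\cQ$ such that, for $u$ as in the statement, some unitary in $\fA$ commutes with $\cP_1$ and conjugates $t$ to within $\delta$ of $ut$.

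In this step $\lambda$ and $\fA_n$ refer to the single partial isometry $t$ and to $\cP_1$. Choose $N>8/\delta$, and colour $X_0$ by the $c$ atoms generated by $\cP_1^{3N+1}$. Take $Q,L,n$ from Lemma \ref{finite} for $cN$ colours and tolerance $\delta/8$. Let $\cQ$ be the partition by $n$-windows.

Given $u$, identify $X_0$ with $X_0\times\{0\}$ and apply Lemma \ref{base}, with $K$ the union of the graphs of $\theta^{-j}u\theta^j$ for $0\le j\le n$. Then $b(\theta^{-j}uy)=b(\theta^{-j}y)$ whenever either side is defined. Let $O\subseteq\Per_N(\tau)$ be an orbit. Restrict $\theta$ to the finite set $C=b^{-1}(O)$, and add $b(y)$ to the colour of $y$. By the last equation $u$ preserves the $n$-windows of this restriction. Points of the same colour are tail equivalent, so both hypotheses of Lemma \ref{finite} hold. Extend the resulting unitary constantly along the sheets of $b$ near $O$, and by $1$ elsewhere. We obtain a unitary $w^O\in\fA_{3N+1}$ which preserves each space $H_\omega=\ell^2(b^{-1}(\omega))$.

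The operator $w^Ot-utw^O$ maps $H_\omega$ into $H_{\tau\omega}$. Its norm on $H_\omega$ is a locally constant function of $\omega\in\Omega_0$, and is less than $\delta/8$ on $O$. Using Remark \ref{patch}, we patch the $w^O$ into a unitary $w'\in\fA_{3N+1}$ for which this estimate holds on $\Per_N(\tau)$. It then holds on a clopen neighbourhood $V\subseteq\Omega_0$ of that set. As $\tau$ is injective on $V$,
\[
\|(w't-utw')1_{b^{-1}V}\|\le\delta/8 .
\]

Apply Lemma \ref{marker}(ii) to $\Omega\setminus V$. Let $g_j$ be the characteristic function of the set of $y$ for which the orbit of $b(y)$ first meets the marker set at time $j$, and put $g=1-\sum_{j<2N}g_j\le1_{b^{-1}V}$. These projections commute with $u$ and $w'$, and $\lambda(g_{j+1})\le g_j$. Put $w_{2N}=w'g_{2N}$, and define
\[
w_j=u\bigl(\lambda(w_{j+1})+g_j-\lambda(g_{j+1})\bigr)\quad(0\le j<2N),\qquad w=w'g+\sum_{j<2N}w_j .
\]
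Then $w$ is a unitary in $\fA_{N+1}$. The operator $wt-utw$ vanishes on $g_1,\dots,g_{2N}$, and agrees with $w't-utw'$ on $g-g_{2N}$. Hence the unitary $z=w^*u\lambda(w)+1-tt^*\in\fA_N$ satisfies
\[
zt=w^*utw,\qquad\|(z-1)(1-\lambda(g_0))\|\le\delta/8 .
\]
Lemma \ref{sweep}(a), with $e=\lambda(g_0)$, gives a unitary $v'$ such that $wv'$ has the required property.

\emph{Step 2.} Now let $\lambda$ and $\fA_n$ refer to $s_1,\dots,s_d$ and $\cP$. Assume $\eps<1$, choose $N>8/\eps$, and take $W$ from Remark \ref{trap}. Apply Lemma \ref{marker}(i) to the $N$-completion of $\sigma_D$ and the set $D\setminus W$, obtaining $M$ and $L_0$. Add $e=1_{M\cap X_0}$ to $\cP$. Use Step 1 with $\cP_1=\cP^{L_0+N+1}\cup\{1_W\}$ and $\delta=\eps/8$. For $u$ as in the statement we obtain $w$, commuting with $\cP_1$ as $u$ does, such that $\|wtw^*-ut\|<\delta$. The unitary
\[
z=w^*\lambda(u^*w)+1-1_D\in\fA_{L_0+N}
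\]
satisfies $zs_a=w^*s_au^*w$. So $zt^*=w^*t^*u^*w$, and therefore $\|(z-1)1_W\|<\delta$. Lemma \ref{sweep}(b), with $f=1_{D\setminus W}$, gives a unitary $v'$, and we take $v=wv'$.
\end{proof}

\begin{example}\label{needed}
Condition (T) cannot be omitted. On $X=\{0,1,\dots,\infty\}^2$ put $\sigma(i,j)=(i+1,j-1)$ for $j\ge1$, and $\sigma(i,0)=(i,0)$. Each finite antidiagonal is both an orbit and a tail equivalence class. Given $\cQ$, all but boundedly many points of a long antidiagonal lie in the atom of $(\infty,\infty)$. Let $u$ permute these points cyclically, so that $u\sigma$ fixes all but one of them. For $V=\{j\ge1\}$, the normalised trace on this antidiagonal is $0$ at $s_V$ and nearly $1$ at $s_Vu^*$.
\end{example}

The next lemma removes short cycles wherever there is room to do so.

\begin{lem}\label{splice}
Let $\theta:W\to Y$ be as in Lemma \ref{base} and injective, and let $\cQ$ be a clopen partition of $Y$. Suppose that whenever two distinct equivalent points of $\Per_N(\theta)$ lie in one atom, their class meets that atom in more than $N$ points. Then for every compact $K\subseteq R$ there is $\rho\in[[R|_Y]]$, preserving the atoms, such that each $y\in\Per_N(\rho\theta)$ satisfies:
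\begin{itemize}
\item[(i)] $\rho y=y$;
\item[(ii)] if $z\ne y$ is equivalent to $y$ and lies in the same atom, then $(y,z)\notin K$ and $z\notin\Per_N(\rho\theta)$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{base}(ii) and (iii), the points to which the hypothesis applies form a compact set. Enlarge $K$ so that each of them is $K$-related to $N$ other points of its atom. Now take $b$ and $\tau$ from Lemma \ref{base} for this $K$. Call two distinct points \emph{mates} if they have the same atom and the same image under $b$. It suffices to find $\rho$, preserving $b$ and the atoms, such that no point of $\Per_N(\rho\theta)$ has a mate.

Let $O\subseteq\Per_N(\tau)$ be an orbit. Among the permutations of $b^{-1}(O)$ which preserve $b$ and the atoms, choose $\rho_O$ so that $\rho_O\theta$ has as few cycles as possible. If a point on a cycle had a mate off that cycle, then composing with their transposition would remove one cycle. So each cycle contains all mates of its points. It is therefore invariant under $\rho_O$, and hence under $\theta$. If its length is at most $N$, it lies in $\Per_N(\theta)$. A point on it which had a mate would then have $N$ mates, all on the cycle, which is impossible.

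Extend $\rho_O$ along the sheets of $b$ near $O$, and by the identity elsewhere. The points of $\Per_N(\rho_O\theta)$ which have mates form a compact set, whose image under $b$ misses a neighbourhood of $O$. Choose $O_i,\Omega_i$ as in Remark \ref{patch}. Let $\rho=\rho_{O_i}$ over $\Omega_i$, and let $\rho$ be the identity elsewhere. Each cycle of $\rho\theta$ of length at most $N$ lies over a single $\Omega_i$, so $\rho$ is as required.
\end{proof}

\section{Real rank zero and the transport category}\label{condK}

A system satisfies \emph{Condition (K)} if no periodic point is isolated in its $G$-orbit. This is unaffected by stabilising.

\begin{lem}\label{noshort}
Assume Condition (K). Fix a frame, a finite family $\cP$ of clopen subsets of $X_0$, $\eps>0$ and $N\ge1$. There are $u\in[[G_0|_{X_0}]]$ with $\Per_N(u\sigma_D)=\emptyset$, and a unitary $v\in C^*(G_0|_{X_0})$ commuting with $\cP$, such that $\|vs_av^*-s_au^*\|<\eps$ for all $a$.
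\end{lem}

\begin{proof}
Let $x$ have period $p$. Consider the residues $j$ modulo $p$ such that there are points $y\ne x$ arbitrarily near $x$ with $(y,j,x)\in G$. There is at least one, by Condition (K). They are closed under addition, since a point very near $x$ can be moved by a bisection through $(y,j,x)$. So $0$ is among them, and $x$ is not isolated in its tail equivalence class.

Take $Q,L,\cQ$ from Proposition \ref{key}. We may assume that $N\ge Q$, and that $\cQ$ is as fine as Remark \ref{trap} requires for a section $W$. By compactness there is a compact $K\subseteq G_0$ which relates each point of $\Per_N(\sigma_D)$ to another point of its atom. The hypothesis of Lemma \ref{splice} is vacuous for $\theta=\sigma|_W$, and we let $u$ be the resulting $\rho$. A cycle of $u\sigma_D$ of length at most $N$ would be a cycle of $\theta$ by part (i) of that lemma, contrary to part (ii). So there is none, and (T) holds vacuously.
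\end{proof}

We can now cut $B$ approximately into two AF pieces, as one does for a groupoid of dynamic asymptotic dimension one \cite{gwy}.

\begin{lem}\label{cut}
Assume Condition (K). Let $F$ be a finite set in the span of the bisections of $G$, let $\cP$ be a finite family of compact open sets, and let $\eps>0$. There are a compact open set $X_0$ supporting $F$ and $\cP$, a unitary $v\in C^*(G_0|_{X_0})$ commuting with $\cP$, a locally constant $f:X_0\to[0,1]$, and a symmetric set $S\subseteq G|_{X_0}$ such that:
\begin{itemize}
\item[(i)] each element of $vFv^*$ is within $\eps$ of the span of the bisections in $S$;
\item[(ii)] $|f(x)-f(y)|\le\eps$ for $(x,j,y)\in S$;
\item[(iii)] the restrictions of $S$ to $\{f<1\}$ and to $\{f>0\}$ lie in compact open principal subgroupoids $H_0$ and $H_1$ with these unit spaces.
\end{itemize}
\end{lem}

\begin{proof}
Choose a frame and $k\ge1$, and enlarge $\cP$, so that $F$ lies in the span of the elements $s_\mu1_Ps_\nu^*$ with $P\in\cP$ and words $\mu,\nu$ of length at most $k$. Choose $n\ge2k/\eps$, and put $T=n+2k$ and $N=2T$. Apply Lemma \ref{noshort} with a small tolerance, and put $\sigma'=u\sigma_D$. Replacing each $s_a$ by $s_au^*$ shows that (i) holds for
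\[
S=\{(x,p-q,y):\sigma'^px=\sigma'^qy,\ 0\le p,q\le k\}\subseteq G .
\]

Let $\tau$ be the $N$-completion of $\sigma'$, and apply Lemma \ref{marker}(ii) to the whole space. Call $j$ a marked time for $x$ if $\tau^jx\in M$. Let $f(x)$ be the function of the distance from $T$ to the marked times which is $1$ up to distance $k$, is $0$ from distance $k+n$, and is linear in between. Then $|f(\sigma'x)-f(x)|\le1/n$, which gives (ii).

On $\{f<1\}$ let $j_0(x)$ be the first marked time after $T$. On $\{f>0\}$ let $j_1(x)$ be the unique marked time at distance less than $k+n$ from $T$. If $(x,p-q,y)\in S$, then from time $k$ onwards the marked times of $x$ and $y$ differ by $p-q$. Hence $j_i(x)-j_i(y)=p-q$ whenever both terms are defined. So (iii) holds with
\[
H_i=\{(x,j_i(x)-j_i(y),y):\sigma'^{\,j_i(x)-l}x=\sigma'^{\,j_i(y)-l}y\text{ for some }0\le l\le j_i(x),j_i(y)\}.\qedhere
\]
\end{proof}

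We regard $B\otimes\K$ as the algebra of $G\times(\N\times\N)$. A projection in it is \emph{diagonal} if it is the characteristic function of a compact open subset of $X\times\N$. Homotopies of partial isometries keep the initial and final projections fixed.

\begin{thm}\label{rr0}
The algebra $B=C^*(X,\sigma)$ has real rank zero if and only if Condition (K) holds. In that case every projection in $B\otimes\K$ is equivalent to a diagonal one, and every partial isometry between diagonal projections is homotopic to a bisection.
\end{thm}

\begin{proof}
If a periodic point is isolated in its orbit, then the quotient of $B$ given by the orbit closure has a corner isomorphic to $C(\mathbf{T})$. So $B$ does not have real rank zero.

Assume Condition (K). We write the argument for elements of $B$. For matrices one applies Lemma \ref{cut} to the entries. Put $\fA^i=C^*(H_i)$ and $\fA^{01}=C^*(H_0\cap H_1)$, and note that the assertions of the theorem hold in these AF algebras. Let
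\[
\chi=1_{\{0<f<1\}},\qquad P=1_{\{f\ge1/2\}},\qquad m=1_{\{1/4<f<3/4\}} .
\]
We write $\approx$ for equality up to an error which tends to zero with $\eps$.

Given a self-adjoint contraction $c_0$, take a self-adjoint contraction $c\approx vc_0v^*$ in the span of the bisections in $S$. It is tridiagonal for the level sets of $\lfloor f/\eps\rfloor$, so $\|[f,c]\|\le4\eps$. The elements $\chi c\chi$ and $\chi f$ lie in a finite-dimensional subalgebra of $\fA^{01}$. By (L3) they are close to commuting elements $c',f'$ of it. Let $q_0$ be the spectral projection of $f'$ for $[1/2,\infty)$, and put $q=q_0+1_{\{f=1\}}$. Then
\[
q-P=q_0-\chi P\approx m(q_0-\chi P)m .
\]
Since $[P,c]=[\chi P,\chi c\chi]$ and $mc=m\chi c\chi$, it follows that $[q,c]\approx[q_0,\chi c\chi]\approx0$. Hence
\[
c\approx qcq+(1-q)c(1-q),
\]
and the two orthogonal summands lie in finite-dimensional subalgebras of $\fA^1$ and $\fA^0$. Thus $B$ has real rank zero. If $c_0$ is a projection, it is equivalent to the sum of a projection in $\fA^1$ and one in $\fA^0$, and so to a diagonal projection.

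Now let $w_0$ be a partial isometry from $1_V$ to $1_{V'}$. Put $V,V'$ in $\cP$, so that $vw_0v^*$ is homotopic to $w_0$. Take $w=1_{V'}w1_V\approx vw_0v^*$ supported in $S$. Then
\[
wPw^*\approx P1_{V'}+[w,P]w^*,\qquad [w,P]w^*\in\fA^{01}.
\]
So $wPw^*\approx1_{V'\cap\{f=1\}}+p$ for a projection $p\in1_{V'}\fA^{01}1_{V'}$. Choose a unitary $y\in1+1_{V'}\fA^{01}1_{V'}$ with $ypy^*$ diagonal. Then $ywP\in\fA^1$ and $yw(1-P)\in\fA^0$ are close to partial isometries of these algebras whose initial and final projections are diagonal and partition $V$ and $V'$. Each of these is homotopic to a bisection. As $y$ is homotopic to $1$, the same is true of $w_0$.
\end{proof}

\begin{dfns}
For a $C^*$-algebra $C$, let $\Pi(C)$ be the category whose objects are the projections in $C\otimes\K$ and whose morphisms are the homotopy classes of partial isometries. It is symmetric monoidal under direct sum.

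The \emph{transport category} $\cT(X,\sigma)$ has as objects the non-negative functions in $C_c(X,\Z)$. For an object $f$ and $0\le g\in C_c(\dom\sigma,\Z)$, the passage from $f+g$ to $f+\sigma_*g$ is a \emph{move} of weight $g$, and its reverse is a move of weight $-g$. A morphism $f\to f'$ is a function $h\in C_c(\dom\sigma,\Z)$ which is the total weight of a finite sequence of moves from $f$ to $f'$. Thus $f-f'=h-\sigma_*h$. Composition and the monoidal structure are both given by addition, and the symmetry is trivial.
\end{dfns}

From now on functors and natural isomorphisms are symmetric monoidal. A path of projections lifts to a path of partial isometries, uniquely up to homotopy. So homotopic homomorphisms induce isomorphic functors on $\Pi$.

\begin{prop}\label{transport}
If Condition (K) holds, then $\Pi(C^*(X,\sigma))$ is equivalent to $\cT(X,\sigma)$.
\end{prop}

\begin{proof}
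By Theorem \ref{rr0} we may restrict to diagonal projections. Send each to its rank function on $X$. Call a bisection a \emph{rearrangement} if it changes only the $\N$-coordinate. Any two rearrangements between the same projections are homotopic. A move of weight $g=\sum1_{V_i}$, with the $V_i$ sections, is implemented by $1\oplus s_g^*$, where $s_g=\bigoplus s_{V_i}$ is determined by $g$ up to rearrangements. Every bisection is a product of rearrangements and implemented moves: cut it into pieces $s_\mu1_Vs_\nu^*$ and treat each piece in its own row.

To define the functor on morphisms we use an index, like the one for quantum walks in \cite{gnvw}. For $x\in\dom\sigma$, consider the regular representation at $x$, and let $P_x$ project onto the span of $\{(y,n,x):n\ge0,\ \sigma^ny=x\}$. It commutes with $C_0(X)$, and with each $s_V$ up to rank one. So the compression of a partial isometry $w$ between diagonal projections is a Fredholm operator between the corresponding subspaces. Its index $h_w(x)$ is homotopy invariant, and additive under products and sums. It is $0$ for a rearrangement and $1_V(x)$ for $s_V^*$. Hence $w\mapsto h_w$ is a full functor onto $\cT(X,\sigma)$.

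To see that it is faithful, let $w=w_r\cdots w_1$ be a unitary in a corner, written as a product of rearrangements and moves of total weight zero. The cyclic matrix with entries $w_i$ has the same class as $w$ in $K_1$ of that corner. Up to rearrangements this matrix is $1\oplus s_g\oplus s_g^*$, where $g$ is the total weight of the forward moves. After one more rearrangement it is a self-adjoint unitary. So the class is zero, and $w$ is homotopic to the identity by (L2).
\end{proof}

\section{The Classification Theorem}\label{class}

\begin{lem}\label{unique}
Assume Condition (K), and fix a frame, a clopen partition $\cP$ of $X_0$ and $\eps>0$. There is a finite set $\mathcal{G}\supseteq\cP$ of bisections in $G|_{X_0}$ with the following property. Let $C$ have real rank zero, and let $\Phi,\Psi:B\to C$ be homomorphisms such that $\Phi(w)$ is homotopic to $\Psi(w)$ for every $w\in\mathcal{G}$. Then there is
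\[
y\in U_0\Bigl(\bigoplus_{P\in\cP}\Phi(1_P)C\Phi(1_P)\Bigr)\quad\text{with}\quad\|y\Phi(s_a)y^*-\Psi(s_a)\|<\eps\text{ for all }a .
\]
\end{lem}

\begin{proof}
Choose $N>12/\eps$. Take $u,v$ from Lemma \ref{noshort} with tolerance $\eps/3$, and put $t_a=s_au^*$. Apply Lemma \ref{marker}(ii) to the $N$-completion of $u\sigma_D$ and the whole space, and put $e=1_{M\cap X_0}$. Form $(\cP\cup\{e\})^{3N}$ using the $t_a$, and let $\cQ$ be the partition it generates. Let $\mathcal{G}$ consist of $\cP$, $\cQ$ and the bisections $1_Vt_a$ with $V\in\cQ$.

Work in $\fA=\Phi(1_{X_0})C\Phi(1_{X_0})$. The unitary
\[
z=\sum_a\Psi(t_a)\Phi(t_a)^*+1-\Phi(1_D)
\]
satisfies $z\Phi(t_a)=\Psi(t_a)$. By hypothesis it lies in $U_0$ of the commutant of $\Phi(\cQ)$. Lemma \ref{sweep}(b), with $f=1$ and $L=2N$, gives $y'$ which conjugates each $\Phi(t_a)$ to within $\eps/3$ of $\Psi(t_a)$. Take $y=\Psi(v)^*y'\Phi(v)$.
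\end{proof}

\begin{prop}\label{homs}
Assume Condition (K), and let $C$ be separable, stable and of real rank zero. Every functor $F:\Pi(B)\to\Pi(C)$ is isomorphic to the functor induced by a homomorphism $B\to C$. Any two such homomorphisms are approximately unitarily equivalent.
\end{prop}

\begin{proof}
Suppose that $\eta$ is an isomorphism between the functors induced by $\Phi$ and $\Psi$. Given the data of Lemma \ref{unique}, take a partition of $X_0$ refining the initial and final sets of $\mathcal{G}$. Add up representatives of $\eta$ at its atoms. Since $C$ is stable, the sum extends to a unitary multiplier. After conjugating $\Phi$ by it, the hypothesis of Lemma \ref{unique} holds because $\eta$ is monoidal and natural. This proves the second assertion.

For the first, exhaust the compact open subsets of $X$ by increasing finite Boolean rings $\mathcal{R}_n$. We construct a homomorphism $\pi:C_0(X)\to C$ and morphisms $\eta_V:F(1_V)\to\pi(1_V)$ which are compatible with disjoint unions. When an atom $V$ splits into atoms $V_i$, choose a representative of $\bigoplus F(1_{V_i})\cong F(1_V)\to\pi(1_V)$ and restrict it to the summands. New atoms are given orthogonal images, using stability. For a section $V$ put $\kappa_V=\eta_VF(s_V)\eta_{\sigma V}^{-1}$. These classes are additive in $V$.

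For each atom $V$ of $\mathcal{R}_n$ which is a section choose $S^n_V\in\kappa_V$, and extend additively. For any section $V$, we then have $S^n_V\in\kappa_V$ for all large $n$. By \eqref{rel}, each sequence of indices tending to infinity defines a homomorphism from $B$ into $\ell^\infty(C)/c_0(C)$, which has real rank zero. By (L1), homotopic partial isometries in $C$ are joined by paths of bounded length. So any two of these homomorphisms are homotopic on each $s_V$, and hence on each bisection.

Apply Lemma \ref{unique} and lift the unitaries. It follows that, for any given data, its conclusion holds for $S^m$ and $S^n$ once $m$ and $n$ are large. After passing to a subsequence we therefore have unitaries $y_n\in1+C$ with the following properties, for each fixed $V$ and all large $n$. The unitary $y_n$ commutes with $\pi(1_V)$, its compression there is homotopic to the identity, and, if $V$ is a section,
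\[
\|y_nS^{n+1}_Vy_n^*-S^n_V\|<2^{-n}.
\]
The conjugates of $(\pi,S^n)$ by $y_1\cdots y_{n-1}$ converge to a family satisfying \eqref{rel}, and so define $\Phi:B\to C$. The class of $y_1\cdots y_n\pi(1_V)$ is eventually constant. Composing it with $\eta_V$ gives morphisms $F(1_V)\to\Phi(1_V)$ which are compatible with disjoint unions and natural for every $s_V$. Extend them to direct sums. They are then natural for rearrangements and moves, and so for all bisections. By Theorem \ref{rr0} they determine an isomorphism of functors.
\end{proof}

\begin{thm}\label{main}
Let $B=C^*(X,\sigma)$ and $B'=C^*(X',\sigma')$ be labelled graph $C^*$-algebras of real rank zero. The following are equivalent.
\begin{itemize}
\item[(i)] $B\otimes\K$ and $B'\otimes\K$ are isomorphic.
\item[(ii)] $B\otimes\K$ and $B'\otimes\K$ are homotopy equivalent.
\item[(iii)] $\cT(X,\sigma)$ and $\cT(X',\sigma')$ are equivalent symmetric monoidal categories.
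\end{itemize}
If $B$ and $B'$ are unital, then $B\cong B'$ if and only if some equivalence in (iii) carries $1_X$ to an object isomorphic to $1_{X'}$.
\end{thm}

\begin{proof}
Both systems satisfy Condition (K) by Theorem \ref{rr0}. Clearly (i) implies (ii), and (ii) implies (iii) by Proposition \ref{transport}. Assume (iii), so that $\Pi(B)$ and $\Pi(B')$ are equivalent, and stabilise the systems. By Proposition \ref{homs}, the equivalence and its inverse are induced by homomorphisms $\Phi$ and $\Psi$, and both composites are approximately unitarily equivalent to identity maps. Elliott's intertwining argument \cite[Corollary 2.3.4]{ror2} gives an isomorphism which is approximately unitarily equivalent to $\Phi$. This proves (i). The isomorphism acts as $\Phi$ does on equivalence classes of projections, so the last statement follows by passing to corners.
\end{proof}

\section{Classification of gauge actions}\label{gaugesec}

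In this section we do not assume Condition (K). Short cycles can then no longer all be removed, and we must carry condition (T) through an intertwining argument. We first put it in a form which refers only to $R$.

\begin{dfn}
A \emph{test} based at $\varphi\in\Aut(R)$ consists of an $R$-map $T$ and integers $Q,L\ge1$. An automorphism $\psi$ \emph{passes} it if $T\psi^Q$ has no two distinct equivalent fixed points of the form $y$ and $(T\varphi^Q)^jy$ with $1\le j\le L$.
\end{dfn}

An automorphism passes every test based at itself.

A \emph{box} consists of a frame, a clopen partition $\cP$ of $X_0$, and integers $l<m$. Its generators are the elements $1_P\otimes e_{ii}$ for $P\in\cP$ and $l\le i\le m$, and $s_a\otimes e_{i,i+1}$ for $l\le i<m$. Each finite subset of $A_c$ lies in the $*$-algebra generated by some box. So the groups $\cV$ of automorphisms which fix the generators of a box form a neighbourhood base at the identity of $\Aut(R)$. On $X_0\times[l,m]$ an element $g\in\cV$ has the form $g(x,i)=(g_ix,i)$, where $\sigma g_i=g_{i+1}\sigma$ on $D$. Below, $\lambda$ and $\fA_n$ refer to $s_1,\dots,s_d$, $\cP$ and $\fA=C^*(G_0|_{X_0})$.

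\begin{prop}\label{stab}
Let $\varphi$ be a translation, inducing $\alpha$ on $A$. Let $F\subseteq A_c$ be finite, let $p\in A_c$ be a projection, and let $\eps>0$. There are a neighbourhood $\cN$ of $\varphi$ and a test based at $\varphi$ with the following property. If $u\in[[R]]$, and $u\varphi$ lies in $\cN$ and passes the test, then there is a unitary $v\in1+A_c$ which commutes with $F$ and satisfies $\|(v-u\alpha(v))p\|<\eps$.
\end{prop}

\begin{proof}
Write $\varphi=w\varphi_0$, with $\varphi_0$ standard and inducing $\alpha_0$. Choose a box whose $*$-algebra contains $F$, $w-1$ and $\alpha_0^{-1}(w-1)$, and such that $p$ is supported in $X_0\times[l,m-1]$. Take $Q,L,\cQ$ from Proposition \ref{key} for $\cP^{m-l}$ and $\eps/d$. Choose $\cN$ so small that, if $u\varphi\in\cN$, then $u\in\cV$ and each $u_i$ commutes with $\cQ$ and $\cP^{m-l}$.

Let $S=\Sigma|_{D\times\{m\}}$. Move each $\psi$ to the right in $(w^{-1}\psi S)^Q$. After shrinking $\cN$, this gives a single $R$-map $T$ with $(w^{-1}\psi S)^Q=T\psi^Q$ for all $\psi\in\cN$. If $\psi=u\varphi$, then $u$ commutes with $w$, and so $w^{-1}\psi S$ is the map $u_m\sigma_D$ on level $m$. Passing the test $(T,Q,L)$ is therefore condition (T) for $u_m$.

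We obtain a unitary $v_m\in\fA_{m-l}$ with $\|v_ms_a-s_au_m^*v_m\|<\eps/d$. For $l\le i<m$ define unitaries
\[
v_i=\lambda(v_{i+1})+u_iv_{i+1}(1-1_D)\in\fA_{i-l}.
\]
Let $v$ be $v_i$ on $X_0\times\{i\}$ for $l\le i\le m$, and $1$ elsewhere. It commutes with the generators of the box. Hence it commutes with $F$, and $\alpha(v)=\alpha_0(v)$. On $X_0\times\{i\}$, with $l\le i<m$, the element $v-u\alpha(v)$ is $c_i=v_i-u_iv_{i+1}=c_i1_D$. Since $u_i1_D=\lambda(u_{i+1})$, we have $c_i=\lambda(c_{i+1})$ for $i\le m-2$, while
\[
c_{m-1}s_a=\lambda(u_m)(s_au_m^*v_m-v_ms_a).
\]
So $\|c_i\|<\eps$ for every $i$.
\end{proof}

Approximations given by (AF2) may fail a test, as in Example \ref{needed}. The next two results correct this.

\begin{lem}\label{correct}
Let $\varphi,\chi$ be translations which agree on $K_0$. Let $\cN$ be a neighbourhood of $\varphi$, let $K\subseteq R$ be compact, and let $N\ge1$. Call $z$ recurrent for $\psi$ if $(\psi^qz,z)\in K$ for some $1\le q\le N$. There is a locally constant colouring of $Z$ by finitely many colours with the following property. For every neighbourhood $\cN'$ of $\varphi$ and every compact $K'\subseteq R$, there are $\psi\in\cN\cap[[R]]\chi$ and $\psi'\in\cN'$ such that, whenever $(\psi^qz,z)\in K$ with $1\le q\le N$:
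\begin{itemize}
\item[(i)] $\psi^qz=\psi'^qz$;
\item[(ii)] if $z'\ne z$ is equivalent to $z$ and has the same colour, then $(z,z')\notin K'$ and $z'$ is not recurrent for $\psi$.
\end{itemize}
\end{lem}

\begin{proof}
For $w\in[[R]]$ we have $(w\psi)^q=w_q\psi^q$, where $w_q\in[[R]]$ is locally constant in $\psi$. So after changing $K$ and shrinking the neighbourhoods we may assume that $\varphi$ is standard. Choose a box with $\cV\varphi\subseteq\cN$, such that each pair in $K$ lies in $X_0\times[l+N,m]$ and merges by level $m$ under $\Sigma|_{D\times\Z}$. Let $n(x)\le\infty$ be the number of times that $\sigma_D$ can be applied to $x$. Refine $\cP$ so that $\min(n,m-l)$ is constant on its atoms, and so that Remark \ref{trap} holds with a section $W$. Identify $X_0$ with $X_0\times\{m\}$, and define an $R$-map
\[
r(x,i)=\sigma_D^{m-i}x\quad\text{on}\quad Z_0=\{(x,i)\in X_0\times[l,m]:n(x)\ge m-i\}.
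\]
For $g\in\cV$ we have $rg=g_mr$.

Suppose that $\psi=g\varphi$ with $g\in\cV$, and that $(\psi^qz,z)\in K$. Write $\psi^jz=(x_j,i-j)$ for $0\le j\le q$. All the $x_j$ lie in one atom, and merging gives $n(x_q)=n(x_0)+q$. So $n(x_j)\ge m-l$ for all $j$. Hence the $\psi^jz$ lie in $Z_0$, and
\[
r(\psi^{j+1}z)=g_m\sigma_Dr(\psi^jz)\quad(j<q),\qquad r(\psi^qz)=r(z).
\]
By Remark \ref{trap},
\begin{equation}\label{roots}
r(\psi^jz)\in\Per_N(g_m\sigma|_W)\quad\text{for }0\le j\le q .
\end{equation}

Let $\cQ$ be the partition generated by $\cP^{m-l}$. Colour $Z_0$ so that $r$ maps each colour class injectively into an atom of $\cQ$, and give $Z\setminus Z_0$ one more colour.

By (AF2) and Remark \ref{windows}, choose $\psi'=g'\varphi\in\cN'\cap[[R]]\chi$ with $g'\in\cV$, so that $\theta'=g'_m\sigma|_W$ and $\theta=\sigma|_W$ have the same $N^2$-windows for $\cQ$. Note that $\theta'=\psi'\Sigma|_W$. We check the hypothesis of Lemma \ref{splice} for $\theta'$.

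Let $y$ have period $q\le N$ for $\theta'$, and suppose that its class $[y]$ meets its atom in at most $N$ points. Then the closure of $[y]$ meets the atom in the same points. The class $[y]$ is invariant under $\psi'^q$, so its closure is invariant under $\varphi^q$ by (AF2). The $N+1$ points $\theta^{iq}y$, $0\le i\le N$, therefore lie in this closure and in the atom. Two of them coincide, so $y$ is periodic for $\sigma$. Since equivalent periodic points of $\sigma$ are equal, the hypothesis holds.

Take $\rho$ from Lemma \ref{splice} for the compact set $(r\times r)(K'\cap(Z_0\times Z_0))$. Using $\tilde\lambda^{m-i}(\rho)$ on $X_0\times\{i\}$ for $l\le i\le m$, extend it to $\tilde\rho\in\cV\cap[[R]]$. This extension fixes $z\in Z_0$ whenever $\rho$ fixes $r(z)$. Put $\psi=\tilde\rho\psi'$. If $(\psi^qz,z)\in K$, then by \eqref{roots} and Lemma \ref{splice}(i) each $\psi^jz$ is fixed by $\tilde\rho$. This gives (i). Part (ii) follows from \eqref{roots} and Lemma \ref{splice}(ii), because $r(z')\ne r(z)$ lie in one atom.
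\end{proof}

\begin{prop}\label{pass}
Let $\varphi,\chi$ be translations. Suppose that $\varphi$ passes finitely many given tests, and that $\varphi$, $\chi$ and the automorphisms at which the tests are based all agree on $K_0$. Then every neighbourhood $\cN$ of $\varphi$ contains an element of $[[R]]\chi$ which passes these tests.
\end{prop}

\begin{proof}
Choose $K$ and $N$ so that, for each of the tests and every $\psi$, a fixed point $y$ of $T\psi^Q$ has $(\psi^Qy,y)\in K$ and $Q\le N$. Lemma \ref{correct} gives a colouring and sequences $\psi_n\in\cN\cap[[R]]\chi$ and $\psi_n'\to\varphi$, corresponding to compact open sets $K'_n$ which increase to $R$.

Suppose that infinitely many $\psi_n$ fail a test $(T,Q,L)$ based at $\varphi_0$, and put $\zeta=T\varphi_0^Q$. Along a subsequence, $T\psi_n^Q$ has distinct equivalent fixed points $y_n$ and $\zeta^jy_n$, where $j$ is constant and $y_n\to y$. By Lemma \ref{correct}(ii) they have different colours, so $y'=\zeta^jy$ differs from $y$. By Lemma \ref{correct}(i), both $y$ and $y'$ are fixed by $T\varphi^Q$.

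No other point of $[y]$ has the colour of $y$. Otherwise a bisection would give $y_n$ a $K'_n$-neighbour of its own colour for large $n$. Now $[y]$ is invariant under $\varphi^Q$, so its closure is invariant under $\varphi_0^Q$. Hence $[y']=\varphi_0^{jQ}[y]$ has the same closure as $[y]$. As $y$ is isolated in that closure, $y\in[y']$. So $\varphi$ fails the test, which is a contradiction.
\end{proof}

\begin{thm}\label{gauge}
Let $B=C^*(X,\sigma)$ and $B'=C^*(X',\sigma')$ be labelled graph $C^*$-algebras.
\begin{itemize}
\item[(i)] Their dimension triples are isomorphic if and only if $B\otimes\K(\ell^2\Z)\otimes\K$ and $B'\otimes\K(\ell^2\Z)\otimes\K$ are equivariantly isomorphic, the action on $\K$ being trivial.
\item[(ii)] There is a scale-preserving isomorphism of the triples if and only if there is a gauge-equivariant isomorphism $B\cong B'$.
\item[(iii)] If $\sigma$ and $\sigma'$ are everywhere defined and surjective, then the factor $\K(\ell^2\Z)$ may be omitted from (i).
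\end{itemize}
\end{thm}

\begin{proof}
The algebra $B\otimes\K(\ell^2\Z)$ is $A\rtimes_\alpha\Z$, with $\alpha$ implemented by the bilateral shift, which has degree $-1$. An equivariant isomorphism preserves fixed point algebras, and preserves this unitary up to an invariant one. This gives each ``if'' statement.

Suppose that the triples are isomorphic. Stabilise both systems and use (AF1) to identify their skew products. We then have translations $\varphi,\chi$ of one relation $R$ which agree on $K_0$. Let $c_0,c_1,\dots$ list the bisections of $R$.

Put $\varphi_{-1}=\chi$, $\varphi_0=\varphi$ and $V_0=V_1=W_0=W_1=1$. We construct translations $\varphi_n$, inducing $\alpha_n$ on $C^*(R)$, and unitaries $V_n,W_n\in1+A_c$. Suppose that $n\ge0$ and that $\varphi_n,V_n,W_n$ are given. Apply Proposition \ref{stab} to $\varphi_n$ with
\[
\eps=2^{-n},\qquad F=\{c_j,V_nc_jV_n^*:j\le n\},
\]
and with $p$ a unit for $V_nc_j$ and $V_nW_nc_j$, $j\le n$. We obtain a test $\mathfrak{t}_n$ and an open neighbourhood $\cN_n$ of $\varphi_n$. Shrink it so that its members agree on $c_0,\dots,c_n$, and so that $\cN_n\subseteq\cN_{n-1}$ if $n\ge1$. By Proposition \ref{pass} there is
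\[
\varphi_{n+1}=u_{n-1}\varphi_{n-1}\in\cN_n,\qquad u_{n-1}\in[[R]],
\]
which passes $\mathfrak{t}_n$, and also $\mathfrak{t}_{n-1}$ if $n\ge1$, because $\varphi_n$ does. For $n\ge1$, Proposition \ref{stab} now gives a unitary $v_{n-1}$ for $u_{n-1}$. With $k=n-1$ put
\[
z_k=v_k^*u_k\alpha_k(v_k),\qquad V_{k+2}=v_kV_k,\qquad W_{k+2}=V_k^*z_kV_kW_k .
\]
This completes the construction.

For $i\in\{0,1\}$ and $n\equiv i\pmod2$, induction gives
\[
\Ad(V_n^*)\circ\alpha_n\circ\Ad(V_n)=\Ad(W_n)\circ\alpha_i .
\]
Along each parity the sequences $V_nc_jV_n^*$ and $V_n^*c_jV_n$ are eventually constant. So $\Ad(V_n)$ converges to an approximately inner automorphism $\beta_i$. For $j\le n$ we have
\[
\|(W_{n+2}-W_n)c_j\|<2^{-n},\qquad\|(W_{n+2}^*-W_n^*)c_j\|<2^{-n}.
\]
So $W_n$ converges strictly, along each parity, to a unitary multiplier $W^{(i)}$. The whole sequence $\alpha_n$ converges pointwise, and therefore
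\[
\beta_0\circ\Ad(W^{(0)})\circ\alpha_0\circ\beta_0^{-1}=\beta_1\circ\Ad(W^{(1)})\circ\alpha_1\circ\beta_1^{-1}.
\]
As $\varphi_1\in[[R]]\chi$, the automorphisms induced by $\varphi$ and $\chi$ are cocycle conjugate, by an automorphism which is trivial on $K_0$. Taking crossed products gives an isomorphism as in (i) which induces the given isomorphism of triples.

The algebras in (ii) and (iii) are the corners given by the invariant multiplier projections $1\otimes e_{00}\otimes e_{00}$ and $1\otimes e_{00}\otimes1$. Two multiplier projections of an AF algebra are equivalent if the projections of the algebra beneath them realise the same $K_0$-classes; this is the usual back-and-forth argument. In (ii) these classes form the scale. In (iii) they form the whole positive cone, because level $0$ meets every $R$-class. Both statements follow.
\end{proof}

\section{Applications to homeomorphisms and shift spaces}\label{examples}

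\subsection{Aperiodic homeomorphisms}
If $\sigma$ is a homeomorphism of $X$, then $C^*(X,\sigma)=C_0(X)\rtimes_\sigma\Z$, and Condition (K) says that $\sigma$ has no periodic points. Theorems \ref{rr0} and \ref{main} give the following, with no assumption of minimality or recurrence.

\begin{cor}
Let $\sigma$ and $\sigma'$ be homeomorphisms without periodic points of compact, totally disconnected metric spaces $X$ and $X'$. Then $C(X)\rtimes_\sigma\Z$ and $C(X')\rtimes_{\sigma'}\Z$ have real rank zero. They are isomorphic if and only if they are unitally homotopy equivalent, and if and only if there is an equivalence $\cT(X,\sigma)\to\cT(X',\sigma')$ which preserves the class of the constant function $1$.
\end{cor}

\subsection{Algebras with trivial $K_1$}
If $K_1(B)=0$ then $1-\sigma_*$ is injective on $C_c(\dom\sigma,\Z)$, by the computation of $K$-theory in \cite{bcp}. There is then at most one morphism between two objects of $\cT(X,\sigma)$. So the category is equivalent to its monoid of isomorphism classes.

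\begin{cor}
Two labelled graph $C^*$-algebras of real rank zero with trivial $K_1$-groups are stably isomorphic if and only if their Murray--von Neumann semigroups are isomorphic.
\end{cor}

\subsection{Presentations of shift spaces}
Let $(E,\cL)$ be a left-resolving labelled graph over a finite alphabet, with no sinks or sources. Let $\cB$ consist of the finite unions of its generalised vertices \cite{bp2}, and let $\Z\cB$ be the ordered group generated by their characteristic functions. The associated map $\sigma$ is everywhere defined and surjective, and $\sigma_*$ restricts on $\Z\cB$ to
\[
\Lambda(1_F)=\sum_a1_{r(F,a)} .
\]
Every element of $C(X,\Z)$ is carried into $\Z\cB$ by a power of $\sigma_*$. So the dimension triple is $\varinjlim(\Z\cB,\Lambda)$. It depends only on the numbers of symbols in the entries of the symbolic matrix system of \cite{bp2,mat}. Theorem \ref{gauge}(iii) therefore gives the following.

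\begin{cor}
Let $(E,\cL)$ and $(E',\cL')$ be as above. Suppose that $\Lambda$ and $\Lambda'$ are shift equivalent, in the sense that there are $n\ge1$ and positive homomorphisms $P:\Z\cB\to\Z\cB'$ and $P':\Z\cB'\to\Z\cB$ with
\[
P\Lambda=\Lambda'P,\qquad P'\Lambda'=\Lambda P',\qquad P'P=\Lambda^n,\qquad PP'=\Lambda'^n .
\]
Then $C^*(E,\cL,\cB)\otimes\K$ and $C^*(E',\cL',\cB')\otimes\K$ are gauge-equivariantly isomorphic.
\end{cor}

\begin{example}
For the presentation of the Dyck shift $D_N$ in \cite{bp2}, a generalised vertex records a word of opening brackets. So $\Z\cB=C(\{1,\dots,N\}^{\N},\Z)$, and
\[
(\Lambda f)(x_1x_2\cdots)=f(x_2x_3\cdots)+\sum_{i=1}^Nf(ix_1x_2\cdots).
\]
By Theorem \ref{gauge}(ii), the dimension triple of this operator, with order unit $1$, characterises the Dyck algebra and its gauge action among all labelled graph algebras.
\end{example}

\end{document}
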